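\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}

\title{Simple representations of truncated shifted quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
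\subjclass[2020]{Primary 17B37 (17B10, 14M15, 05E10)}
\keywords{Shifted quantum affine algebras, truncations, category $\mathcal O$, Demazure crystals, Bott--Samelson varieties, $QQ$-systems}

\begin{document}

\begin{abstract}
We classify the simple modules in the category $\cO$ of a truncated shifted quantum affine algebra, for all finite types and all truncation parameters. Their highest $\ell$-weights are given by a Demazure recursion in a monomial crystal for the unfolded simply-laced diagram. Their $q$-characters form a basis of the space of sections of a line bundle on a Bott--Samelson variety. This gives a formula for their number, and shows that descent to a truncation is detected by $\ell$-weights alone. As applications, we establish the extended $QQ$-system among simple modules in all types, and we show that the parametrization by Langlands dual $q$-characters conjectured by Hernandez is incomplete in every non simply-laced type.
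\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a simple complex Lie algebra and let $q\in\CC^*$ be not a root of unity. The shifted quantum affine algebras $\cU_q^\mu(\hat\g)$ of Finkelberg and Tsymbaliuk \cite{FT} have distinguished quotients, called truncations. These depend on a tuple of polynomials $Z$ and are closely related to quantized $K$-theoretic Coulomb branches. Hernandez \cite{H} parametrized the simple modules $L(\Psi)$ in the category $\cO$ of the shifted algebras by rational $\ell$-weights $\Psi$. He proved that only finitely many of them descend to a given truncation, and he found which ones for $\g=\mathfrak{sl}_2$. For non simply-laced $\g$ he conjectured a parametrization by Langlands dual $q$-characters.

In this paper we determine the set $\sB(Z)$ of those $\Psi$ for which $L(\Psi)$ descends, with no restriction on $\g$ or $Z$. The answer involves a simply-laced Dynkin diagram $\Delta$, whose components have type $A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ when $\g$ has type $B_n$, $C_n$, $F_4$, $G_2$.

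\smallskip
Our main results are the following.
\begin{enumerate}
\item The classification. Starting from $Z=\Psi=1$, all pairs $(Z,\Psi)$ with $\Psi\in\sB(Z)$ are produced by two operations: multiplying $Z$ and $\Psi$ by the same linear factor, and applying to $\Psi$ a crystal operator of type $\Delta$.
\item A criterion: $L(\Psi)$ descends as soon as the eigenvalues of the truncation series on $L(\Psi)$ are polynomials.
\item The identification of the Grothendieck group of a truncation with the dual of a generalized Demazure module of type $\Delta$, and a formula for the number of simple modules.
\item A formula for the $q$-characters of extremal simple modules as generalized minors, and the extended $QQ$-system for them in all types.
\item A counterexample to part (C) of \cite[Conjecture 12.2]{H} in each non simply-laced type.
\end{enumerate}

\smallskip
We now compare with earlier work. For simply-laced $\g$, the highest weights of truncated shifted Yangians form the product monomial crystal \cite{KTWWY}, which Gibson \cite{G} described by Demazure operators. In that case, Kamnitzer, Labelle, Leroux-Lapierre, Pinet and Weekes \cite{KLLPW} related the Grothendieck group to Bott--Samelson varieties and proved the conjecture of Frenkel and Hernandez \cite{FH} on extended $QQ$-systems. So (1), (3) and (4) are essentially known in types $ADE$, and the idea of using Bott--Samelson varieties in this problem comes from \cite{G,KLLPW}.

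For non simply-laced $\g$, the diagram $\Delta$ appeared in the work of Nakajima and Weekes \cite{NW}. Varagnolo and Vasserot \cite{VV} described the category $\cO$ of the Coulomb branch by quiver Hecke algebras and showed that its Grothendieck group is a representation of type $\Delta$. They computed this representation in examples and left the general case open, together with a conjectural rule for the highest $\ell$-weights \cite[Conjecture 4.4.14]{VV}. They were the first to observe that Hernandez's conjecture misses some simple modules \cite[Remark 4.4.15]{VV}. Hernandez and Zhang \cite{HZ} proved that each simple module descends to some explicit truncation; we use their theorem for negative prefundamental modules. The cluster structures related to (4) in non simply-laced types are studied in \cite{GHL}.

We work directly with the truncations of \cite{H}, without Coulomb branches or quiver Hecke algebras. Restriction to rank one shows that each $q$-character is regular along the boundary of a Bott--Samelson variety, which bounds the number of simple modules from above. A locality property of simple modules lets us send one root of a truncation series to infinity, and this produces enough modules to reach the bound.

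\smallskip
The paper is organized as follows. Section \ref{s:set} fixes notation and states the main theorem (Theorem \ref{main}). Section \ref{s:loc} contains the locality lemma and the computations in rank one. In Section \ref{s:bs} we prove the upper bound (Proposition \ref{upper}). In Section \ref{s:inf} we send a root to infinity (Proposition \ref{estab}). Section \ref{s:cl} completes the classification, and Section \ref{s:app} gives the applications.

\section{Truncations and the unfolded diagram}\label{s:set}

In this section we recall what we need about truncations, we introduce the diagram $\Delta$ and its crystal operators, and we state the main theorem. Numbers in \cite{H} refer to the arXiv version.

\subsection{Reminder - the category $\cO^{sh}$}
Let $C=(C_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, with minimal symmetrizer $(r_i)$. Put $B_{ij}=r_iC_{ij}$, $q_i=q^{r_i}$ and $r=\max r_i$. The algebra $\cU_q^\mu(\hat\g)$ has Drinfeld generators $x^\pm_{i,m}$, $\phi^\pm_{i,m}$, and $\cO^{sh}$ is the sum over $\mu$ of the categories $\cO$ of these algebras.

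We disregard twists by constant one-dimensional modules. Thus an $\ell$-weight is a Laurent monomial in the $\Psi_{i,a}=(1-\delta_{ij}za)_{j\in I}$, where $i\in I$ and $a\in\CC^*$. Let $\Sigma_{ij}=\{C_{ij}+1,C_{ij}+3,\dots,-C_{ij}-1\}$ for $j\neq i$, a set with $-C_{ij}$ elements, and put
$$\Lambda_{i,a}=\Psi_{i,aq_i}\Psi_{i,aq_i^{-1}}\prod_{j\neq i}\prod_{s\in\Sigma_{ij}}\Psi_{j,aq^s}^{-1},\qquad A_{i,a}=\Lambda_{i,aq_i^{-1}}\Lambda_{i,aq_i}^{-1}.$$
The $\Lambda_{i,a}$ are multiplicatively independent. We write $\Psi\preceq Z$ if $Z\Psi^{-1}$ is a product of $\Lambda_{i,a}$'s.

The simple objects of $\cO^{sh}$ are the $L(\Psi)$ \cite[Theorem 4.12]{H}. The $\ell$-weights of $L(\Psi)$ are products of $\Psi$ by $A_{i,a}^{-1}$'s \cite[Theorem 5.11]{H}. The fusion product of highest $\ell$-weight modules is a highest $\ell$-weight module, whose $q$-character is the product of the $q$-characters \cite[Theorem 5.4]{H}.

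\subsection{Reminder - truncations}
Let $Z$ be a product of $\Psi_{i,a}$'s. The truncation with parameter $Z$ is defined in \cite[Section 10]{H} by means of Cartan--Drinfeld series $A_i^{\mathcal Z,\pm}(z)$. We use the normalized series
$$\sA_i(z)=(A^{\mathcal Z,+}_{i,0})^{-1}A_i^{\mathcal Z,+}(zq_i).$$
Its eigenvalue for the $\ell$-weight $Z\prod\Lambda_{j,a}^{-c_{j,a}}$ is $\prod_a(1-za)^{c_{i,a}}$.

\begin{defi}
A module \emph{descends to $Z$} if each $\sA_i(z)$ acts on each of its weight spaces as a polynomial in $z$. We let $\sB(Z)$ be the set of $\Psi$ such that $L(\Psi)$ descends to $Z$.
\end{defi}

The set $\sB(Z)$ parametrizes, up to sign-twist, the simple objects of the category $\cO^\lambda_{\mathcal Z}=\bigoplus_\mu\cO^\lambda_{\mu,\mathcal Z}$ of \cite[Section 11]{H}. Indeed, if $\Psi\in\sB(Z)$ then $\Psi=Z\prod\Lambda_{i,a}^{-v_{i,a}}$ with $v\geq0$ \cite[Lemma 11.6]{H}. By \cite[Proposition 10.7, Remark 11.5]{H}, the other defining relations need only be checked on a highest weight vector. There they say that the eigenvalue of $\overline\phi_i^{\,+}$ is a square root of $\prod_a(aq_i^{-1})^{v_{i,a}}$, and they determine the eigenvalue of $\overline\phi_i^{\,-}$. They are met by a constant twist, unique up to sign-twist.

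We use three known facts. Here $h^\vee$ is the dual Coxeter number and $w_0\alpha_i=-\alpha_{\bar i}$.
\begin{enumerate}
\item[(T1)] If $\Psi\in\sB(Z)$, every $\ell$-weight of $L(\Psi)$ is $\preceq Z$ \cite[Remark 11.10]{H}.
\item[(T2)] If two highest $\ell$-weight modules descend to $Z_1$ and $Z_2$, their fusion product descends to $Z_1Z_2$ \cite[Proposition 12.5]{H}. In particular $\sB(Z_1)\sB(Z_2)\subset\sB(Z_1Z_2)$.
\item[(T3)] We have $\Psi_{\bar i,aq^{-rh^\vee}}^{-1}\in\sB(\Psi_{i,a})$. This is \cite[Theorem 5.4]{HZ} for a negative prefundamental module.
\end{enumerate}

\subsection{Positions and colours}
A \emph{position} is a pair $p=(i,a)\in I\times\CC^*$, and $i$ is its node. Put
$$p^\pm=(i,aq_i^{\mp2}),\qquad \sigma_p=aq_i,\qquad X_p=\Psi_{i,\sigma_p},\qquad A_p=A_{i,\sigma_p},\qquad t_p=\Lambda_{i,a}^{-1}.$$
Let $\cN(p)$ be the set of positions $(j,aq_j^{-1}q^s)$ with $j\ne i$ and $s\in\Sigma_{ij}$. Then
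\begin{equation}\label{tp}
t_p=X_p^{-1}X_{p^+}^{-1}\prod_{p'\in\cN(p)}X_{p'},\qquad A_p^{-1}=t_p/t_{p^-}.
\end{equation}
We think of a monomial $t^c=\prod t_p^{c_p}$ as a configuration of points. Multiplication by $A_p^{-1}$ moves one point from $p^-$ to $p$.

The \emph{colour} of $p$ is its class for the equivalence relation generated by $p\sim p^+$. Join the colours of $p$ and $p'$ by an edge when $p'\in\cN(p)$. Each connected component of this graph is a simply-laced Dynkin diagram. For simply-laced $\g$ it is that of $\g$. Otherwise it has one copy of the short nodes and $r$ copies of the long nodes, which gives the types listed in the Introduction.

In a component all parameters have the form $a=a_0q^{-d}$ for a fixed $a_0$, and we call the integer $d$ the \emph{depth} of $(i,a)$. Positions of adjacent colours never have the same depth. Moreover, $\cN(p)$ consists of the first position deeper than $p$ in each colour adjacent to that of $p$. Both statements are read off from the definition of $\cN(p)$, in the three cases $r_i=r_j$, $r_i>r_j$ and $r_i<r_j$.

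Write $Z=\prod X_p^{\lambda_p}$. Let $\Delta$ be a finite union of components containing the colours of all $p$ with $\lambda_p>0$, and let $d_0$ be a lower bound for the depths of these $p$. Number $1,2,3,\dots$, by weakly increasing depth, the positions with colour in $\Delta$ and depth $\geq d_0$. We identify such a position with its number $k$, and denote its colour by $\iota_k$. Every colour of $\Delta$ occurs infinitely often in $(\iota_k)$. Words of this kind occur in the theory of Q-data \cite{FO}.

Let $\mathbf G$ be the simply connected semisimple group of type $\Delta$, with Weyl group $W_\Delta$, simple roots $\alpha_\iota$ and fundamental weights $\omega_\iota$. For $p$ of colour $\iota$ we set $\wt X_p=\omega_\iota$, so that $\wt t_p=-\alpha_\iota$.

\subsection{Crystal operators}
Let $\Psi=\prod X_p^{\nu_p}$ and let $\iota$ be a colour. The \emph{$\iota$-word} of $\Psi$ is formed as follows. Run through the positions $p$ of colour $\iota$ by increasing depth. For each one, write $\max(\nu_p,0)$ signs $+$ and then $\max(-\nu_{p^+},0)$ signs $-$, all labelled by $p$. Match the signs as brackets, each $-$ with a later $+$. What remains unmatched is $+^{\varphi}\,-^{\varepsilon}$, and this defines $\varphi_\iota(\Psi)$ and $\varepsilon_\iota(\Psi)$. Put
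\begin{align*}
\tf_\iota\Psi&=\Psi\,t_p, &&\text{where $p$ labels the last unmatched $+$,}\\
\te_\iota\Psi&=\Psi\,t_p^{-1}, &&\text{where $p$ labels the first unmatched $-$.}
\end{align*}
They are undefined when there is no such sign. By \eqref{tp}, each operator reverses the sign in question and leaves the rest of the $\iota$-word and its matching unchanged. So they are mutually inverse where defined, and $\varphi_\iota-\varepsilon_\iota=\langle\wt\Psi,\alpha_\iota^\vee\rangle$. This is the rule of the Nakajima--Kashiwara monomial crystal \cite{K}, applied to a word which need not alternate between adjacent colours.

Define $\sC_0=\{1\}$ and, keeping only the terms which are defined,
\begin{equation}\label{rec}
\sC_m=\bigcup_{n\geq0}\tf_{\iota_m}^{\,n}\big(X_m^{\lambda_m}\,\sC_{m-1}\big).
\end{equation}

\subsection{Statement}
Let $f_\iota$ be the negative Chevalley generators of $\mathbf G$, let $y_\iota(t)=\exp(tf_\iota)$, and let $v_\iota$ be a highest weight vector of the fundamental module $V(\omega_\iota)$. Put
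$$\mathbf y_k=\cdots y_{\iota_{k+2}}(t_{k+2})\,y_{\iota_{k+1}}(t_{k+1})\,y_{\iota_k}(t_k),\qquad \Phi=\bigotimes_k(\mathbf y_kv_{\iota_k})^{\otimes\lambda_k}.$$
So $\Phi$ is a formal series of bounded degree in the $t_k$, with values in $V_Z=\bigotimes_kV(\omega_{\iota_k})^{\otimes\lambda_k}$. Let $\cD(Z)$ be the finite-dimensional space of the series $\langle\xi,\Phi\rangle$, for $\xi\in V_Z^*$. Clearly $\cD(Z_1Z_2)$ is spanned by $\cD(Z_1)\cD(Z_2)$. Let $D_\iota(e^\gamma)=(e^\gamma-e^{s_\iota\gamma-\alpha_\iota})/(1-e^{-\alpha_\iota})$ be the Demazure operators, and put
$$\mathrm{ch}_m=D_{\iota_m}\Big(e^{\lambda_m\omega_{\iota_m}}D_{\iota_{m-1}}\big(\cdots D_{\iota_1}(e^{\lambda_1\omega_{\iota_1}})\cdots\big)\Big).$$
Finally, put $F_\Psi=Z^{-1}\chi_q(L(\Psi))$.

\begin{thm}\label{main}
Let $\g$ and $Z$ be arbitrary, and let $m$ be sufficiently large.
\begin{enumerate}
\item For an $\ell$-weight $\Psi$ the following are equivalent:
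\begin{enumerate}
\item[(i)] $L(\Psi)$ descends to $Z$;
\item[(ii)] every $\ell$-weight of $L(\Psi)$ is $\preceq Z$;
\item[(iii)] $\Psi\in\sC_m$.
\end{enumerate}
\item The $F_\Psi$, for $\Psi\in\sB(Z)$, form a basis of $\cD(Z)$. This space is the dual of a $\mathbf G$-submodule of $V_Z$.
\item The set $\sB(Z)$ is stable under all $\te_\iota$ and $\tf_\iota$, and $\sum_{\Psi\in\sB(Z)}e^{\wt\Psi}=\mathrm{ch}_m$.
\end{enumerate}
\end{thm}

The shift $\mu$ of $L(\Psi)$ is the image of $\wt\Psi$ under the map which sends $\omega_\iota$ to $\omega_i^\vee$, where $i$ is the node of $\iota$. So (3) counts the simple modules of each truncated algebra separately.

\section{Locality and rank one}\label{s:loc}

We show that the part of $L(\Psi)$ which involves a given set of positions only depends on $\Psi$ near these positions. We then deduce the form of the $q$-characters in rank one.

\subsection{Local root operators}
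Let $M$ be in $\cO^{sh}$. Define $x_i^\pm(g)$, linearly in $g\in\CC[u^{\pm1}]$, by $x_i^\pm(u^m)=x_{i,m}^\pm$. By \cite[Proposition 4.10]{H}, on each weight space of $M$ the map $g\mapsto x_i^\pm(g)$ kills a non-zero ideal, and the $\phi_i^\pm(z)$ are expansions of one rational operator $\phi_i(z)$. The Chinese remainder theorem gives a decomposition
$$x_i^\pm(g)=\sum_px_p^\pm(g)$$
over the positions $p$ with node $i$. On each weight space, $x_p^\pm(g)$ depends only on a finite jet of $g$ at $u=\sigma_p$. It therefore makes sense for any $g$ regular at $\sigma_p$. Such decompositions are used in \cite{MY}.

Put $\rho_{ij}(z,u)=(q^{B_{ij}}-zu)/(1-q^{B_{ij}}zu)$. For $p$ with node $j$, the defining relations and \cite[proof of Theorem 9.12]{H} give
\begin{align}
\phi_i^+(z)\,x_p^\pm(g)&=x_p^\pm\big(\rho_{ij}(z,u)^{\pm1}g\big)\,\phi_i^+(z),\label{r1}\\
\sA_i(z)\,x_p^-(g)&=x_p^-\Big(\Big(\frac{1-zuq_i^{-1}}{1-zuq_i}\Big)^{\delta_{ij}}g\Big)\,\sA_i(z),\label{r2}\\
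[x_p^+(g),x_{p'}^-(h)]&=\frac{\delta_{p,p'}}{q_j-q_j^{-1}}\Res_{u=\sigma_p}g(u)h(u)\phi_j(u^{-1})\frac{du}u.\label{r3}
\end{align}
By \eqref{r1}, the operator $x_p^\pm(g)$ multiplies $\ell$-weights by $A_p^{\pm1}$.

\subsection{Locality}
Let $S$ be a set of positions. Let $\cU_S$ be the algebra generated by the Cartan--Drinfeld subalgebra and the $x_p^\pm(g)$ with $p\in S$. Let $L(\Psi)_S$ be the sum of the $\ell$-weight spaces of $L(\Psi)$ whose $\ell$-weights are products of $\Psi$ by $A_p^{-1}$'s with $p\in S$. It is spanned by the products of operators $x_p^-(g)$, $p\in S$, applied to a highest weight vector $w$.

\begin{lem}\label{local}
Let $R$ be a Laurent monomial in the $X_p$ with $p\notin S$. Let $M'$ be a $\cU_S$-subquotient of a module in $\cO^{sh}$. Suppose that $M'$ is generated by a common eigenvector $w'$ of $\ell$-weight $\Psi R$, killed by the $x_p^+(g)$ with $p\in S$. Then there is a surjective linear map $\theta:M'\to L(\Psi)_S$ whose kernel is a $\cU_S$-submodule, and such that
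$$\theta\circ\phi_i^+(z)=R_i(z)\,\phi_i^+(z)\circ\theta\qquad(i\in I).$$
\end{lem}

\begin{proof}
We absorb into $R$ the constant by which the two $\ell$-weights may differ. Let $\mathcal T$ be the direct sum, over all sequences $(p_1,\dots,p_n)$ in $S$, of the rings $\CC[[u_1-\sigma_{p_1},\dots,u_n-\sigma_{p_n}]]$. Let $i_s$ be the node of $p_s$. Define $\pi:\mathcal T\to L(\Psi)_S$ by
$$\pi\big(h_1(u_1)\cdots h_n(u_n)\big)=x^-_{p_1}(h_1)\cdots x^-_{p_n}(h_n)\,w,$$
and define $\pi':\mathcal T\to M'$ in the same way with $w'$. On each summand these maps depend only on a finite jet. For $p\in S$ with node $i$, relations \eqref{r1} and \eqref{r3} give
$$\phi_i^+(z)\pi(H)=\pi\Big(\Psi_i(z)\prod_s\rho_{ii_s}(z,u_s)^{-1}H\Big),\qquad x_p^+(g)\pi(H)=\pi\Big(\partial_p\big(g(u)\Psi_i(u^{-1})\big)H\Big),$$
the first formula being valid for every $i$. Here
$$\partial_p(G)H=\frac1{q_i-q_i^{-1}}\sum_{s:\,p_s=p}\Res_{u_s=\sigma_p}G(u_s)\prod_{s'>s}\rho_{ii_{s'}}(u_s^{-1},u_{s'})^{-1}H\,\frac{du_s}{u_s},$$
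where we expand in the other variables before taking the residue. The same formulas hold for $\pi'$, with $\Psi R$ in place of $\Psi$. In particular $\pi'$ is surjective.

We prove by induction on $n$ that $\pi'(H)=0$ implies $\pi(H)=0$. This is clear for $n=0$. Let $n>0$. Applying $x_p^+(g)$ to $\pi'(H)=0$ and using the induction hypothesis, we get $x_p^+(g(u)R_i(u^{-1}))\pi(H)=0$ for all $p\in S$ and all $g$. As $R_i(u^{-1})$ is regular and non-zero at $\sigma_p$, the vector $\pi(H)$ is killed by all $x_p^+(g)$ with $p\in S$. By \eqref{r3} it is also killed by those with $p\notin S$. Since $L(\Psi)$ is simple, $\pi(H)=0$.

So $\pi=\theta\circ\pi'$ for a unique $\theta$. The formulas above show that $\theta$ has the stated properties.
\end{proof}

Applying the lemma to $M'=L(\Psi R)_S$, and then exchanging the roles of $\Psi$ and $\Psi R$, we obtain
\begin{equation}\label{locchar}
\chi_q(L(\Psi R)_S)=R\,\chi_q(L(\Psi)_S).
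\end{equation}

\subsection{Characters in rank one}
Put $T_p=t_p+t_{p^+}+t_{p^{++}}+\cdots$, so that $t_p=T_p-T_{p^+}$. For a colour $\iota$ define
$$\chi_\iota(\Psi)=\prod_{(p,p')}\frac{T_p-T_{p'}}{t_p}\ \prod_{p}\frac{T_p}{t_p}.$$
The first product is over the matched pairs of the $\iota$-word of $\Psi$, with labels $p$ for the $-$ and $p'$ for the $+$. The second is over the unmatched signs $-$. By \eqref{tp} this is a series in the $A_p^{-1}$. For $i\in I$, let $\chi^{(i)}(\Psi)$ be the product of the $\chi_\iota(\Psi)$ over the colours with node $i$.

\begin{lem}\label{sl2}
For $\g=\mathfrak{sl}_2$ we have $\chi_q(L(\Psi))=\Psi\,\chi^{(1)}(\Psi)$.
\end{lem}

\begin{proof}
Suppose first that all signs are matched. A pair $(p,p')$ corresponds to the Kirillov--Reshetikhin module $L(X_{p^+}^{-1}X_{p'})$, whose normalized $q$-character is $(T_p-T_{p'})/t_p$. The $q$-strings of two such modules lie in different colours, or are nested, or are separated by a gap. So they are in general position, and the tensor product of these modules is simple \cite{CP}. This proves the formula in this case.

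In general, multiply $\Psi$ by a monomial $R$ which adds a very shallow $-$ for each unmatched $+$ and a very deep $+$ for each unmatched $-$. Let $S$ be the complement of the positions $p$ such that $X_p$ occurs in $R$. Apply \eqref{locchar} and the first case. A factor of the character which starts at one of the new signs $-$ contributes only its term $1$. A factor which ends at one of the new signs $+$ is a truncation of $T_p/t_p$. Letting the new signs go to infinity gives the result.
\end{proof}

Now let $\g$ be arbitrary and fix $i\in I$. As in \cite{FM}, decompose $L(\Psi)$ according to the exponents of the $A_p$ with node $\neq i$. Each summand is a module in the category $\cO$ for the rank one algebra at the node $i$, and its $\ell$-weights are determined by their $i$-th components. By Lemma \ref{sl2},
\begin{equation}\label{restr}
\chi_q(L(\Psi))=\sum_{\Psi'}n_{\Psi'}\,\Psi'\chi^{(i)}(\Psi'),\qquad n_{\Psi'}\geq0.
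\end{equation}
The summand containing $w$ is generated by $w$, and a vector in it killed by the $x_{i,m}^+$ is killed by all $x_{j,m}^+$. So it is simple, and its character is $\Psi\chi^{(i)}(\Psi)$.

For $\Psi=Zt^v$ put
$$\zeta_p(v)=\lambda_p+\sum_{p':\,p\in\cN(p')}v_{p'}.$$
It depends only on the exponents of $t^v$ in the colours adjacent to that of $p$. By \eqref{tp}, the exponent of $X_p$ in $\Psi$ is $\nu_p=\zeta_p(v)-v_p-v_{p^-}$. Put
$$\Pi_\iota(\Psi)=\chi_\iota(\Psi)\prod_{p\text{ of colour }\iota}t_p^{v_p}.$$

\begin{lem}\label{deg}
Suppose that no negative exponent occurs in $\Pi_\iota(\Psi)$. Then $0\leq v_p\leq\zeta_p(v)$ for all $p$ of colour $\iota$, and $\Pi_\iota(\Psi)$ is a polynomial in the $T_p$, of degree at most $\zeta_p(v)$ in $T_p$.
\end{lem}

\begin{proof}
Let $n_p=\max(-\nu_{p^+},0)$ be the number of signs $-$ labelled $p$. Each corresponding factor of $\chi_\iota(\Psi)$ contains the term $t_{p^+}/t_p$, and every factor contains the term $1$. So $t_p$ occurs in $\Pi_\iota(\Psi)$ with exponent $v_p-n_p$, whence $v_p\geq n_p\geq0$. Applied to $p^-$, this gives $v_{p^-}\geq-\nu_p$, that is, $v_p\leq\zeta_p(v)$.

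Form a longer word by writing, for each $p$, first $\zeta_p(v)-v_p$ signs $+$ and then $v_p$ signs $-$, labelled $p$. It is obtained from the $\iota$-word by inserting, for each $p$, exactly $v_p-n_p$ matched pairs with labels $(p,p^+)$. Since $t_p=T_p-T_{p^+}$, we get
\begin{equation}\label{Pi}
\Pi_\iota(\Psi)=\prod_{(p,p')}(T_p-T_{p'})\prod_pT_p,
\end{equation}
the products being over the matched pairs and the unmatched signs $-$ of the longer word. Exactly $\zeta_p(v)$ signs have label $p$, which gives the bound.
\end{proof}

\section{Bott--Samelson varieties and an upper bound}\label{s:bs}

We prove that the degree bounds of Lemma \ref{deg} force a $q$-character to be a section of a line bundle on a Bott--Samelson variety. For a series $F$, we write $F|_m$ for the result of discarding all monomials which involve some $t_k$ with $k>m$.

\subsection{Reminder - generalized Demazure modules}
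Let $\mathbf B\subset\mathbf G$ be the positive Borel subgroup and $\mathbf P_\iota\supset\mathbf B$ the minimal parabolic subgroups. Let $\Gamma_m$ be the space of regular functions $s$ on $\mathbf P_{\iota_m}\times\cdots\times\mathbf P_{\iota_1}$ such that
\begin{equation}\label{equiv}
s(g_mb_m,\,b_m^{-1}g_{m-1}b_{m-1},\,\dots,\,b_2^{-1}g_1b_1)=s(g_m,\dots,g_1)\prod_{k\le m}\omega_{\iota_k}(b_k)^{\lambda_k}\qquad(b_k\in\mathbf B).
\end{equation}
These are the sections of a line bundle on the Bott--Samelson variety $\mathfrak X_m$, the quotient by this action of $\mathbf B^m$. It is smooth and projective, and the points $(y_{\iota_m}(t_m),\dots,y_{\iota_1}(t_1))$ form a dense open subset $\mathbb A^m$. The next theorem holds for any word, reduced or not.

\begin{thm}[{\cite[Theorems 5 and 6]{LLM}}]\label{llm}
Every element of $\Gamma_m$ has the form
$$\Big\langle\xi,\ \bigotimes_{k\leq m}(g_m\cdots g_kv_{\iota_k})^{\otimes\lambda_k}\Big\rangle.$$
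The dual of $\Gamma_m$ is the generalized Demazure module spanned by these tensors, and its character is $\mathrm{ch}_m$.
\end{thm}

Restriction to $\mathbb A^m$ thus identifies $\Gamma_m$ with $\cD(Z)|_m$. This space depends only on $\lambda_1,\dots,\lambda_m$. Once $m$ is past the last $k$ with $\lambda_k>0$, the generalized Demazure modules form an increasing sequence of subspaces of $V_Z$, and the $m$-th one is stable under $\mathbf P_{\iota_m}$. So they stabilize to a $\mathbf G$-submodule, whose dual is $\cD(Z)$. For large $m$ we conclude that:
\begin{itemize}
\item the map $\cD(Z)\to\cD(Z)|_m$ is bijective;
\item $\mathrm{ch}_m$ is $W_\Delta$-invariant, and it is the character of $\cD(Z)$ when $t^c$ is given the weight $\wt(Zt^c)$.
\end{itemize}

\subsection{Regularity along the boundary}
In this subsection $T_k$ stands for $T_k|_m$. For each colour $\iota$, the $T_k$ with $k\leq m$ and $\iota_k=\iota$ may replace the corresponding $t_k$ as coordinates.

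\begin{lem}\label{hartogs}
Let $F\in\CC[t_1,\dots,t_m]$. Suppose that, for every colour $\iota$ and every monomial $t^{c}$ in the variables of the other colours, the coefficient $F_c$ of $t^{c}$ in $F$ has degree at most $\zeta_k(c)$ in each $T_k$. Then $F\in\cD(Z)|_m$.
\end{lem}

\begin{proof}
The polynomial $F$ defines a section $s$ over $\mathbb A^m$, and we must show that it has no pole on $\mathfrak X_m$. We have $\mathbf P_\iota=y_\iota(\CC)\mathbf B\sqcup\dot s_\iota\mathbf B$. So each point of $\mathfrak X_m$ has a unique representative in which each $g_k$ lies in $y_{\iota_k}(\CC)$ or equals $\dot s_{\iota_k}$. The points with at least two entries $\dot s_{\iota_k}$ form a subset of codimension at least $2$. It is thus enough to exclude a pole along the set of points with a single such entry, say of colour $\iota$.

Let $Y=Y_m\times\cdots\times Y_1$, where $Y_k$ is the subgroup $SL_2\subset\mathbf P_\iota$ if $\iota_k=\iota$, and $Y_k=y_{\iota_k}(\CC)$ otherwise. The morphism $Y\to\mathfrak X_m$ is dominant, and its image contains the set above. So it suffices to prove that $s$ is regular as a function on $Y$.

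Let $(g_m,\dots,g_1)\in Y$, and write $g_k=y_{\iota_k}(s_k)$ when $\iota_k\neq\iota$. Let $h_k\in SL_2$ be the product, in decreasing order of $l$, of the $g_l$ with $l\geq k$ and $\iota_l=\iota$; in particular $h_{m+1}=1$. Let $(a_k,a'_k)$ be its first column. Where all $a_k\neq0$, we have $h_k=y_\iota(a'_k/a_k)b_k$ with $b_k\in\mathbf B\cap SL_2$ and $\omega_\iota(b_k)=a_k$. The positive root subgroup of colour $\iota$ commutes with $y_\kappa(\CC)$ for $\kappa\ne\iota$. Hence $g_k=b_{k+1}^{-1}y_{\iota_k}(t_k)b_k$, where
\begin{itemize}
\item $T_k=a'_k/a_k$ if $\iota_k=\iota$;
\item $t_k=a_{k+1}s_k$ if $\iota_k$ is adjacent to $\iota$;
\item $t_k=s_k$ in the other cases.
\end{itemize}
If $\iota_l$ is adjacent to $\iota$, then $a_{l+1}=a_k$ for the position $k\in\cN(l)$ of colour $\iota$ (and $a_{l+1}=1$ if $k>m$). By \eqref{equiv},
$$s(g_m,\dots,g_1)=F(t)\prod_{\iota_k=\iota}a_k^{\lambda_k}=\sum_c\Big(\prod_ls_l^{c_l}\Big)\,F_c\big((a'_k/a_k)_k\big)\prod_{\iota_k=\iota}a_k^{\zeta_k(c)}.$$
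By hypothesis this is a polynomial in the $s_l$, $a_k$, $a'_k$. So $s\in\Gamma_m$, and Theorem \ref{llm} applies.
\end{proof}

\subsection{The upper bound}
Let $\sB'(Z)$ be the set of $\Psi$ satisfying condition (ii) of Theorem \ref{main}. By (T1) it contains $\sB(Z)$.

\begin{prop}\label{upper}
Let $\Psi=Zt^v\in\sB'(Z)$.
\begin{enumerate}
\item In each component, a shallowest position $p$ with $v_p>0$ has $\lambda_p>0$.
\item $F_\Psi\in\cD(Z)$.
\end{enumerate}
In particular $|\sB'(Z)|\leq\dim\cD(Z)$.
\end{prop}

\begin{proof}
No negative exponent occurs in $F_\Psi$, and \eqref{restr} has no cancellation. So Lemma \ref{deg} applies to each $\Psi'$ with $n_{\Psi'}>0$ and each colour with node $i$. For $\Psi'=\Psi$ it gives $v_p\leq\zeta_p(v)$ for all $p$, which implies (1).

Thus $v$ is supported on the numbered positions. The other monomials of $F_\Psi$ are obtained from $t^v$ by moving points deeper within their colours. So $F_\Psi$ is a homogeneous series in the $t_k$, and $t^v$ is its leading monomial for the lexicographic order with $t_1>t_2>\cdots$. In particular the $F_\Psi$ are linearly independent.

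Let $\iota$ be a colour with node $i$. Within one term of \eqref{restr} the exponents at the nodes $\neq i$ are constant, and they determine the $\zeta_p$ for $p$ of colour $\iota$. By Lemma \ref{deg}, the polynomial $F_\Psi|_m$ satisfies the hypothesis of Lemma \ref{hartogs}. Hence $F_\Psi|_m\in\cD(Z)|_m$ for all $m$. Truncation is injective on $\cD(Z)$ for large $m$, so one element of $\cD(Z)$ agrees with $F_\Psi$ in all truncations.
\end{proof}

\section{Sending a point to infinity}\label{s:inf}

We construct new simple modules which descend to $Z$, by freezing one point very deep. This is analogous to the restriction functors of \cite{KWWY}, but we only need its effect on characters.

For $F=\langle\xi,\Phi\rangle\in\cD(Z)$ put $E_\iota F=\langle\xi,f_\iota\Phi\rangle$. If $l$ is large and $\iota_l=\iota$, then $\Phi|_l=y_\iota(t_l)\Phi|_{l-1}$. Hence
\begin{equation}\label{Edef}
(E_\iota F)|_{l-1}\ \text{ is the coefficient of $t_l$ in }F|_l.
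\end{equation}
On a polynomial in the $T_k$ of colour $\iota$, this operation is $\sum_k\partial/\partial T_k$.

\begin{prop}\label{estab}
For $\Psi\in\sB(Z)$, the series $E_\iota F_\Psi$ is a linear combination, with non-negative integer coefficients, of the $F_{\Psi'}$ with $\Psi'\in\sB(Z)$.
\end{prop}

\begin{proof}
Take $l=(i,a)$ large and of colour $\iota$. Let $S_l$ be the set of all positions other than $l,l+1,\dots$. Let $M\subset L(\Psi)$ be the sum of the $\ell$-weight spaces for the $Zt^c$ with $c_l=1$ and $c_k=0$ for $k>l$. It is finite-dimensional. If $p\in S_l$ then $p^-\in S_l$, so $M$ is stable under $\cU_{S_l}$.

Let $M'$ be a composition factor of the $\cU_{S_l}$-module $M$. A common eigenvector of maximal weight in $M'$ generates it, and is killed by the $x_p^+(g)$ with $p\in S_l$. Its $\ell$-weight is $\Psi't_l$, where $\Psi'=Zt^{v'}$ and $v'\geq0$ is supported in $\{1,\dots,l-1\}$. By \eqref{tp}, $R=t_l$ involves only the $X_k$ with $k\geq l$. Since $M'$ is simple, Lemma \ref{local} gives a bijection $\theta:M'\to L(\Psi')_{S_l}$. Together with \eqref{Edef}, this yields
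\begin{equation}\label{Eexp}
(E_\iota F_\Psi)|_{l-1}=\sum_{\Psi'}n^{(l)}_{\Psi'}\,F_{\Psi'}|_{l-1},\qquad n^{(l)}_{\Psi'}\in\mathbb Z_{\geq0}.
\end{equation}
Truncate this identity further, at a smaller value of $l$. The terms for which $v'$ leaves the smaller range disappear, and the others remain linearly independent. So $n^{(l)}_{\Psi'}=n_{\Psi'}$ does not depend on $l$, once $l$ is large and beyond the support of $v'$.

Suppose $n_{\Psi'}>0$. The series $\sA_j(z)$ is polynomial on $M'$, and $\theta$ transforms it into $(1-za)^{\delta_{ij}}\sA_j(z)$. So the latter is polynomial on $L(\Psi')_{S_l}$. On the other hand, the eigenvalue of $\sA_i(z)$ on the highest weight vector of $L(\Psi')$ is a polynomial. By \eqref{r2}, the operator $\sA_i(z)$ on $L(\Psi')_{S_l}$ can then have a pole at $z=b^{-1}$ only if $(i,b)=p^-$ with $p\in S_l$. As $l^+\notin S_l$, there is no pole at $z=a^{-1}$. Hence all $\sA_j(z)$ are polynomial on $L(\Psi')_{S_l}$.

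These subspaces exhaust $L(\Psi')$ as $l\to\infty$, so $\Psi'\in\sB(Z)$. The set $\sB(Z)$ is finite by Proposition \ref{upper}, and the result follows from \eqref{Eexp}.
\end{proof}

\begin{cor}\label{eclosed}
The set $\sB(Z)$ is stable under the $\te_\iota$.
\end{cor}

\begin{proof}
Let $\Psi=Zt^v\in\sB(Z)$ with $\varepsilon=\varepsilon_\iota(\Psi)>0$. In $E_\iota F_\Psi=\sum n_{\Psi'}F_{\Psi'}$, keep the monomials whose exponents in the colours $\neq\iota$ are those of $t^v$. Points only move deeper, so only the $\Psi'$ with these same exponents contribute. By the statement following \eqref{restr}, we get
$$E_\iota\Pi_\iota(\Psi)=\sum n_{\Psi'}\Pi_\iota(\Psi'),$$
the sum being over these $\Psi'$. The operator $\sum_k\partial/\partial T_k$ kills the differences in \eqref{Pi}. Therefore
\begin{equation}\label{Emax}
E_\iota^{\,\varepsilon}\,\Pi_\iota(\Psi)=\varepsilon!\ \Pi_\iota(\te_\iota^{\,\varepsilon}\Psi),\qquad E_\iota^{\,\varepsilon+1}\Pi_\iota(\Psi)=0,
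\end{equation}
and similarly for each $\Psi'$. All these series have non-negative coefficients. So $\varepsilon_\iota(\Psi')\leq\varepsilon-1$ whenever $n_{\Psi'}>0$, and
$$\varepsilon\,\Pi_\iota(\te_\iota^{\,\varepsilon}\Psi)=\sum_{\varepsilon_\iota(\Psi')=\varepsilon-1}n_{\Psi'}\,\Pi_\iota(\te_\iota^{\,\varepsilon-1}\Psi').$$
Comparing leading monomials, we find $\Psi'\in\sB(Z)$ with $\te_\iota^{\,\varepsilon-1}\Psi'=\te_\iota^{\,\varepsilon}\Psi$. Then $\Psi'=\te_\iota\Psi$.
\end{proof}

\section{The classification}\label{s:cl}

We now prove Theorem \ref{main}. Let $\mathcal S(Z)$ be the span of the $F_\Psi$ with $\Psi\in\sB(Z)$. By Proposition \ref{upper}, it is contained in $\cD(Z)$.

\subsection{Fundamental parameters}
Let $Z=X_k$, with colour $\iota$ and node $i$. By (T3), $\sB(Z)$ contains an element $\Psi=X_p^{-1}$, where $p$ has node $\bar i$. Its weight is a weight of $V(\omega_\iota)$, and we claim that it is the lowest one.

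Indeed, the map from weights of $\mathbf G$ to coweights of $\g$ described after Theorem \ref{main} sends simple roots to simple coroots. So it preserves heights. It sends both $\wt\Psi$ and $w_0\omega_\iota$ to $-\omega^\vee_{\bar i}$. (For non simply-laced $\g$ we have $\bar i=i$, and the involution $-w_0$ of $\Delta$ preserves the node of each colour.) The lowest weight is the only weight of $V(\omega_\iota)$ at that height, which proves the claim.

So $\mathcal S(Z)$ contains $\langle\xi,\Phi\rangle$, where $\xi$ is dual to a lowest weight vector. This $\xi$ generates the irreducible module $V(\omega_\iota)^*$ under the transposes of the $f_\kappa$. By Proposition \ref{estab}, $\mathcal S(Z)$ is stable under all $E_\kappa$. Hence $\mathcal S(Z)=\cD(Z)$.

\subsection{General parameters}
The space $\cD(Z)$ is spanned by products of elements of the $\cD(X_k)$, with $\lambda_k$ factors for each $k$. By the fundamental case, $Z\cD(Z)$ is spanned by the $q$-characters of fusion products of simple modules which descend to the $X_k$. By (T2), these fusion products descend to $Z$, and so do their simple subquotients. Therefore $\mathcal S(Z)=\cD(Z)$, and
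$$\dim\cD(Z)=|\sB(Z)|\leq|\sB'(Z)|\leq\dim\cD(Z).$$
This proves the equivalence of (i) and (ii), part (2), and the character formula in (3).

By Corollary \ref{eclosed}, $\sB(Z)$ meets each $\iota$-string of the crystal in an upper segment. The sum of $\langle\wt\Psi,\alpha_\iota^\vee\rangle$ over such a segment is non-negative, and it vanishes only if the segment is empty or is the whole string. The sum over all of $\sB(Z)$ is zero, because $\mathrm{ch}_m$ is $W_\Delta$-invariant. So $\sB(Z)$ is a union of whole strings, which proves (3).

\subsection{The recursion}
Put $Z_m=\prod_{k\leq m}X_k^{\lambda_k}$. The one-dimensional module $L(X_k)$ descends to $X_k$. So (T2) and the stability under the $\tf_\iota$ give $\sC_m\subset\sB(Z_m)$ for all $m$.

Conversely, let $\mathsf V_m(Z)$ be the set of $v$ supported in $\{1,\dots,m\}$ such that $Zt^v\in\sB(Z)$. For $\Psi=Zt^v\in\sB(Z)$, the polynomial $F_\Psi|_m$ has leading monomial $t^v$ if $v\in\mathsf V_m(Z)$, and is zero otherwise. By part (2), $\mathsf V_m(Z)$ is therefore the set of leading exponents of the non-zero elements of $\cD(Z)|_m$. In particular it depends only on $\lambda_1,\dots,\lambda_m$.

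We show by induction on $m$ that $\Psi=Z_mt^v$ lies in $\sC_m$ for all $v\in\mathsf V_m(Z_m)$. This is trivial for $m=0$. Let $m>0$, let $\iota=\iota_m$ and $\varepsilon=\varepsilon_\iota(\Psi)$, and write $\te_\iota^{\,\varepsilon}\Psi=Z_mt^{v'}$. This element belongs to $\sB(Z_m)$, and $0\leq v'\leq v$. Its exponent of $X_{m^+}$ is $-v'_m$, and all deeper exponents of colour $\iota$ are zero. As its $\iota$-word has no unmatched $-$, we get $v'_m=0$. Hence
$$v'\in\mathsf V_{m-1}(Z_m)=\mathsf V_{m-1}(Z_{m-1}).$$
By induction $Z_{m-1}t^{v'}\in\sC_{m-1}$, and so $\Psi=\tf_\iota^{\,\varepsilon}(X_m^{\lambda_m}Z_{m-1}t^{v'})\in\sC_m$.

For large $m$ we have $Z_m=Z$, and $\mathsf V_m(Z)$ accounts for all of the finite set $\sB(Z)$. So $\sB(Z)=\sC_m$, and Theorem \ref{main} is proved. \qed

\begin{rem}
The proof gives a direct test. Let $\Psi=Zt^v$, with $v$ and $\lambda$ supported in $\{1,\dots,m\}$. For $k=m,m-1,\dots,1$, apply $\te_{\iota_k}$ as many times as possible, and then divide by $X_k^{\lambda_k}$. The module $L(\Psi)$ descends to $Z$ if and only if the final monomial is $1$.
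\end{rem}

\section{Applications}\label{s:app}

We first compute the $q$-characters of the extremal simple modules and derive the $QQ$-system. We then return to the conjecture of \cite{H}.

\subsection{Generalized minors}
Let $k$ be a position of colour $\iota$. For $Z=X_k$ and large $m$, the formula $\mathrm{ch}_m$ is the character of $V(\omega_\iota)$. So for each $\gamma\in W_\Delta\omega_\iota$ there is a unique $\Psi_{\gamma,k}\in\sB(X_k)$ of weight $\gamma$. Put $Q_{\gamma,k}=\chi_q(L(\Psi_{\gamma,k}))$.

Normalize the extremal vectors by $v_{\omega_\iota}=v_\iota$ and $v_{s_\kappa\gamma}=f_\kappa^nv_\gamma/n!$ when $n=\langle\gamma,\alpha_\kappa^\vee\rangle>0$. For $\delta\in W_\Delta\omega_\iota$, let $[\gamma,\delta](g)$ be the coefficient of $v_\gamma$ in $gv_\delta$. These functions are the generalized minors of \cite{FZ}.

\begin{thm}\label{minor}
We have $Q_{\gamma,k}=X_k\,[\gamma,\omega_\iota](\mathbf y_k)$. Moreover, if $w\in W_\Delta$ and $\ell(ws_\iota)>\ell(w)$, then
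\begin{equation}\label{qq}
Q_{ws_\iota\omega_\iota,k}\,Q_{w\omega_\iota,k^+}-Q_{w\omega_\iota,k}\,Q_{ws_\iota\omega_\iota,k^+}=\prod_{l\in\cN(k)}Q_{w\omega_{\iota_l},l}.
\end{equation}
\end{thm}

\begin{proof}
By Theorem \ref{main}, the two sides of the first formula are proportional. They are equal for $\gamma=\omega_\iota$. Suppose $n=\langle\gamma,\alpha_\kappa^\vee\rangle>0$. The operator $E_\kappa^n/n!$ sends the minor for $s_\kappa\gamma$ to the minor for $\gamma$. We have $\varepsilon_\kappa(\Psi_{s_\kappa\gamma,k})=n$, so by \eqref{Emax} it also sends $F_{\Psi_{s_\kappa\gamma,k}}$ to $F_{\Psi_{\gamma,k}}$. The first formula follows by induction.

Write $\omega=\omega_\iota$, $s=s_\iota$ and $g=\mathbf y_{k+1}$. Then $\mathbf y_kv_\omega=g(v_\omega+t_kv_{s\omega})$, $\mathbf y_{k^+}v_\omega=gv_\omega$, and $\mathbf y_lv_{\iota_l}=gv_{\iota_l}$ for $l\in\cN(k)$. So the left side of \eqref{qq} equals
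$$X_kX_{k^+}t_k\,\big([w\omega,\omega]\,[ws\omega,s\omega]-[ws\omega,\omega]\,[w\omega,s\omega]\big)(g).$$
By \cite[Theorem 1.17]{FZ}, the expression in parentheses is the product of the $[w\omega_\kappa,\omega_\kappa]$ over the colours $\kappa$ adjacent to $\iota$. By \eqref{tp}, $X_kX_{k^+}t_k=\prod_{l\in\cN(k)}X_l$.
\end{proof}

\subsection{The extended $QQ$-system}
The Weyl group $W$ of $\g$ embeds in $W_\Delta$, with $s_i$ mapped to the product of the $s_\kappa$ over the colours $\kappa$ with node $i$. For $w\in W$ and a position $p$ of colour $\iota$, write $\Psi_{w,p}=\Psi_{w\omega_\iota,p}$. This does not depend on $\Delta$, and it is compatible with rescaling all spectral parameters.

Let $\tau_i$ be the automorphism of the group of monomials which sends $X_p$ to $X_pt_p$ if $p$ has node $i$, and fixes the other $X_p$. These are the braid operators used in \cite{FH} to attach an $\ell$-weight to each chamber coweight.

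\begin{cor}\label{fhcor}
If $w=s_{i_1}\cdots s_{i_n}$ is a reduced expression in $W$, then $\Psi_{w,p}=\tau_{i_1}\cdots\tau_{i_n}(X_p)$. Hence the $q$-characters of the simple modules with these highest $\ell$-weights satisfy the extended $QQ$-system \eqref{qq}, for every $\g$.
\end{cor}

Up to the constant one-dimensional factors that we ignore, this is the system conjectured for these modules in \cite{FH} and proved for simply-laced $\g$ in \cite{KLLPW}.

\begin{proof}
Suppose $\ell(s_iw)>\ell(w)$, and let $\kappa$ be a colour with node $i$. Then $w^{-1}\alpha_\kappa>0$, so $\varepsilon_\kappa(\Psi_{w,p})=0$ for all $p$. The element $\Psi_{s_iw,p}$ is obtained from $\Psi_{w,p}$ by applying the maximal power $\tf_\kappa^{\max}$ for each such $\kappa$. This agrees with $\tau_i$ provided that the $\kappa$-words of $\Psi_{w,p}$ contain no sign $-$.

Assume that the $\kappa$-word of $\Psi_1=\Psi_{w,p_1}$ has a sign $-$, with label $p'$. Since $w^{-1}\alpha_\kappa>0$, some $\Psi_2=\Psi_{w,p_2}$ has an unmatched $+$ of colour $\kappa$. After rescaling $p_2$, we may assume that its label is $p'^+$. Extremal weights have multiplicity one in $\sB(X_{p_1}X_{p_2})$, so (T2) gives
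$$\tf_\kappa^{\max}(\Psi_1\Psi_2)=\tf_\kappa^{\max}(\Psi_1)\,\tf_\kappa^{\max}(\Psi_2).$$
Thus the number of unmatched $+$ with label no deeper than $p'^+$ is additive for this product. This number is the maximum of the partial sums of the exponents of colour $\kappa$, taken up to $p'^+$. For $\Psi_2$ the maximum is attained only at $p'^+$. For $\Psi_1$ it is not attained there, since the exponent at $p'^+$ is negative. This contradicts additivity.

Finally, if $\ell(ws_i)>\ell(w)$ and $\iota$ has node $i$, then $w\alpha_\iota>0$ and $ws_i\omega_\iota=ws_\iota\omega_\iota$. So Theorem \ref{minor} applies.
\end{proof}

\subsection{Langlands dual $q$-characters}
Part (C) of \cite[Conjecture 12.2]{H} asserts that $\sB(Z)$ is the set of monomials of a product of Langlands dual $q$-characters, with one factor for each linear factor of $Z$. Applied to $X_p$, to $X_{p'}$ and to $X_pX_{p'}$, it would imply $\sB(X_pX_{p'})\subset\sB(X_p)\sB(X_{p'})$. The failure of (C) was first observed in \cite{VV}. We show that it fails in every case to which it applies.

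\begin{prop}\label{counter}
Let $\g$ be non simply-laced. Let $i$ be the short node adjacent to a long node $j$. Put $p=(i,a)$, $p'=(j,aq^{-3})$ and $Z=X_pX_{p^+}$. Then
$$\Psi=Z\,t_p\,t_{p'}\,t_{p^{++}}$$
belongs to $\sB(Z)$ but not to $\sB(X_p)\sB(X_{p^+})$.
\end{prop}

\begin{proof}
Let $\iota$ and $\kappa$ be the colours of $p$ and $p'$. We have $p'\in\cN(p)$ and $p^{++}\in\cN(p')$. By \eqref{tp}, $Zt_p=\prod_{l\in\cN(p)}X_l$ is polynomial. So $L(Zt_p)$ is one-dimensional and descends to $Z$. As $\Psi=\tf_\iota\tf_\kappa(Zt_p)$, Theorem \ref{main} gives $\Psi\in\sB(Z)$.

Suppose $\Psi=\Psi_1\Psi_2$ with $\Psi_1\in\sB(X_p)$ and $\Psi_2\in\sB(X_{p^+})$. The variable $t_{p^+}$ does not occur in $Z^{-1}\Psi$, so Proposition \ref{upper}(1) gives $\Psi_2=X_{p^+}$. Then the $\iota$-word of $\Psi_1$ consists of two signs $-$, labelled $p$ and $p^{++}$. Hence $\te_\iota\Psi_1=X_pt_{p'}t_{p^{++}}$ lies in $\sB(X_p)$. This contradicts Proposition \ref{upper}(1).
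\end{proof}

\begin{example}
Let $\g$ be of type $B_2$, with $r_1=2$ and $r_2=1$, and let $Z=(1,(1-z)(1-zq^{-2}))$. Then $\Delta$ has type $A_3$, and the word begins with the colours $2,1,2,3$, with $\lambda_1=\lambda_3=1$. For large $m$,
$$\mathrm{ch}_m=D_{w_0}\big(e^{\omega_2}D_1D_2(e^{\omega_2})\big)=\mathrm{ch}\,V(2\omega_2)+\mathrm{ch}\,V(\omega_1+\omega_3).$$
So the truncation has $20+15=35$ simple modules up to sign-twist. The product of the two six-term Langlands dual $q$-characters computed in \cite[Section 12.5]{H} has only $32$ distinct monomials. The missing module given by Proposition \ref{counter} has highest $\ell$-weight
$$\Big((1-z)(1-zq^{-4}),\ \frac1{1-zq^{-6}}\Big).$$
\end{example}

\begin{rem}
Parts (A) and (B) of the same conjecture assert only inclusions. They place $\sB(Z)$ between the monomials of the Langlands dual $q$-character and those of the $q$-character of a tensor product of Kirillov--Reshetikhin modules. Proposition \ref{counter} does not contradict them, and we do not prove them here. Theorem \ref{main} determines $\sB(Z)$ itself, so both become combinatorial statements about the sets $\sC_m$.
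\end{rem}

\end{document}
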